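\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand\ZZ{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Growth of a facet in the stochastic Ising model]{Growth of a facet in the
stochastic Ising model at fixed low temperature: the layer nucleation law up to
logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of the Ising model on $\ZZ^d$, $d\ge3$, at a fixed
low temperature and in a small field $h>0$, started from a flat horizontal
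interface between ``$+$'' and ``$-$'' spins. The classical theory of crystal
growth predicts that such an interface advances only by nucleating new layers, at
a speed exponentially small in $h^{-(d-2)}$. We prove this law up to logarithmic
factors in the exponent. Until time $\exp(h^{-(d-2)}|\log h|^{-c})$ the interface
gains at most $|\log h|^c$ layers, while for every $z$ it gains $z$ layers within
time $z\exp(h^{-(d-2)}|\log h|^{c})$. Both bounds come from one equilibrium
inequality, which removes a droplet from the top down by flipping clusters of a
reflected copy of the system. No cluster expansion is used.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest predictions of the theory of crystal growth concerns the speed
of a perfect facet. For the stochastic Ising model it takes the following form.

Fix a low temperature and a dimension $d\ge3$. Fill the lower half of $\ZZ^d$ with
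``$+$'' spins and the upper half with ``$-$'' spins, switch on a small field
$h>0$, and run the Glauber dynamics. At $h=0$ the horizontal interface is rigid
\cite{Do,vB}, so in order to advance it must first create a terrace of height one.
A terrace of radius $r$ costs a free energy of order $r^{d-2}$ along its rim and
gains an amount of order $hr^{d-1}$ from the field. It therefore tends to shrink
unless $r$ is at least of order $1/h$, and one expects the speed
\begin{equation}\label{eq:law}
v(h)=\exp\bigl(-\Theta(h^{-(d-2)})\bigr),\qquad h\downarrow0 .
\end{equation}
For $d=3$ this is the law of growth by two-dimensional nucleation \cite{BCF,Hi}.
It is in sharp contrast with the linear response $v(h)\propto h$ expected of a
rough interface \cite{Sp}.

The rigorous results closest to \eqref{eq:law} are of three kinds. At fixed low
temperature, Schonmann \cite{Sc} proved that the ``$-$'' phase decays through the
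nucleation of droplets in the bulk, in a time $\exp(\Theta(h^{-(d-1)}))$; for
$d=2$ the constant was found in \cite{SS}. This bounds the time at which the
``$+$'' phase reaches a given height, but on a much longer scale than
\eqref{eq:law}. When instead the field is fixed and the temperature tends to zero,
growth by successive nucleations was analyzed in \cite{DS} for $d=2$ and by Cerf
and Manzo \cite{CM} for all $d$. In that limit critical terraces have bounded
size. Finally, exponentially slow passage from one layer to the next is known for
solid-on-solid surfaces above a wall \cite{CeM,CLMST,GL}, which have neither
overhangs nor bulk phases. For the Ising model at fixed temperature we know of no
proof of either inequality in \eqref{eq:law}.

In this paper we prove both, with the loss of a power of $|\log h|$ in the
exponent; see Section \ref{sec:results}. The argument has two parts.
\begin{enumerate}[(i)]
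\item \emph{An equilibrium inequality.} The Peierls map does not control a
terrace, because the entropy of a terrace is proportional to its area and its
energy only to its perimeter. We fold the lattice along the plane of the terrace,
as in van Beijeren's proof of rigidity \cite{vB}. The sites whose spin agrees with
that of their mirror image carry a ferromagnet. Flipping some of its
Fortuin--Kasteleyn clusters removes the terrace and gains the energy of its rim.
(Cluster moves built from lattice reflections are familiar in simulations
\cite{HB}.) If this is done at the top of a droplet, only a thin cap is affected,
and the field has little influence. Repeating the operation peels off as much
volume as we wish.

\item \emph{Comparison dynamics.} Applied to the ``$+$'' phase, the inequality
produces a bottleneck, which we exploit with a restricted ensemble as in
\cite{Sc}. Applied to the ``$-$'' phase, it shows that a ``$-$'' wall is screened
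within a polylogarithmic distance. The interface can then be pushed forward by
equilibrating thin slabs. Moving an interface through thin layers with the help of
monotonicity is an established technique at zero field \cite{Su,MT,CMST}. We
handle the random boundary conditions of the slabs by censoring, as in \cite{MT}.
\end{enumerate}

\section{Model and preliminaries}\label{sec:model}

We call $x_d$ the height of $x\in\ZZ^d$ and write $|x|$ for the supremum norm.
Intervals consist of integers, a box is a product of intervals, and connectivity
refers to nearest neighbors. Let $\Lambda\subset\ZZ^d$ be finite and
$\eta\in\{-1,+1\}^{\ZZ^d}$. The Gibbs measure $\pi^\eta_\Lambda$ is supported on
the configurations that equal $\eta$ outside $\Lambda$, and
\[
\pi^\eta_\Lambda(\sigma)\propto
\exp\Bigl(\beta\sum_{\{x,y\}}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Bigr),
\]
where the first sum runs over the edges that meet $\Lambda$. We write
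$\pi^\pm_\Lambda$ if $\eta\equiv\pm1$, and $m^*=m^*(\beta)$ for the spontaneous
magnetization.

In the dynamics in $\Lambda$, each spin of $\Lambda$ is resampled at rate one from
its conditional law given the others, and the spins outside $\Lambda$ are frozen.
We allow $\Lambda$ to be infinite here. The configuration at time $t$ is
$\sigma(t)$.

\subsection{Preliminary results}
Unless another reference is given, the facts below can be found in \cite{Ma}.

\subsubsection{Monotonicity}
We drive all dynamics by the same Poisson clocks and uniform variables. This
coupling preserves the pointwise order. Freezing spins to ``$-$'' lowers a
trajectory, and freezing them to ``$+$'' raises it. In particular, for
$\Delta\subset\Lambda$ we have
$\pi^-_\Delta\preceq\pi^\eta_\Lambda\preceq\pi^+_\Delta$, where $\preceq$ denotes
stochastic domination. If $\mu\preceq\nu$, an ordered coupling $(\sigma,\sigma')$
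of the two laws satisfies
\begin{equation}\label{eq:couple}
\PP(\sigma_x\ne\sigma'_x)=\tfrac12\bigl(\nu(\sigma_x)-\mu(\sigma_x)\bigr).
\end{equation}

\subsubsection{Censoring}\label{sec:cens}
Suppose that the initial law has a decreasing density with respect to
$\pi^\eta_\Lambda$. Then suppressing all updates outside a fixed subset of
$\Lambda$ makes the law at time $t$ stochastically smaller \cite{PW},
\cite[Theorem 2.5]{MT}.

\subsubsection{A rough bound on mixing}\label{sec:rough}
Let $|h|\le1$, and let $\Delta$ be a box whose sections orthogonal to $e_1$
contain $s$ sites. There is $C=C(\beta,d)$ such that, for every boundary and
initial condition, the dynamics in $\Delta$ is within total variation distance
$e^{-|\Delta|}$ of equilibrium at all times $t\ge|\Delta|^3e^{Cs}$. This is the
canonical path bound; see also \cite{Sc}.

\subsubsection{Finite speed of propagation}\label{sec:speed}
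There is $C=C(d)$ with the following property. If $r\ge C(t+1)$ and two dynamics
have the same initial spins and the same frozen sites within distance $r$ of $x$,
then they agree at $x$ at time $t$ with probability at least $1-e^{-r}$.

\subsubsection{Outer boundaries}\label{sec:outer}
Let $K\subset\ZZ^n$, $n\ge2$, be finite and connected. Its outer boundary
$\partial K$ is the set of oriented edges with tail in $K$ and head in the
infinite component of $\ZZ^n\setminus K$. The Loomis--Whitney inequality gives
$|\partial K|\ge|K|^{(n-1)/n}$. If edges on a common unit square are declared
adjacent, then $\partial K$ is connected \cite{Ti}. Hence at most $C_0^s$ outer
boundaries with $s$ edges have a given site among their tails, where $C_0=C_0(n)$.

\medskip
\noindent{\bf Notational conventions.} Constants $C$ depend only on $\beta$ and
$d$ and may change from line to line. In Sections
\ref{sec:lower}--\ref{sec:wall}, $h>0$ is small enough in terms of $\beta$ and
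$d$, except in the statement of Theorem \ref{th:peel}. We set
\[
\kappa=\frac{d-2}{d-1}\in[1/2,1).
\]

\section{Results}\label{sec:results}

Let $\xi$ be the configuration with $\xi_x=+1$ if $x_d\le0$ and $\xi_x=-1$
otherwise. For the dynamics in $\ZZ^d$ started from $\xi$, define the
magnetization profile and the passage time at height $z$ by
\[
m(t,z)=\EE\,\sigma_{ze_d}(t),\qquad \tau(z)=\inf\{t\ge0:\ m(t,z)\ge0\}.
\]

\begin{theo}\label{th:main}
Let $d\ge3$. There is $\beta_0(d)$ such that for every $\beta\ge\beta_0(d)$ there
are $c,h_0>0$ with the following property. For $0<h<h_0$ put
\[
t_\pm=\exp\bigl(h^{-(d-2)}|\log h|^{\pm c}\bigr).
\]
Then
\begin{enumerate}[(i)]
\item $m(t,z)\le-m^*+\sqrt h$ for all $z\ge|\log h|^c$ and $t\le t_-$;
\item $m(t,z)\ge m^*-\sqrt h$ for all $z\ge1$ and $t\ge z\,t_+$.
\end{enumerate}
\end{theo}

\begin{rem}\
\begin{enumerate}
\item The theorem gives $t_-\le\tau(z)\le zt_+$ for $z\ge|\log h|^c$. Hence,
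uniformly in $|\log h|^c\le z\le\sqrt{t_-}$, the mean speed over the first $z$
layers is
\[
z/\tau(z)=\exp\bigl(-h^{-(d-2)+o(1)}\bigr).
\]
It vanishes faster than every power of $h$, so there is no linear response.
\item By monotonicity, (i) holds for every initial configuration that is ``$-$''
at positive heights. By symmetry, a finite ``$+$'' droplet of any size cannot
invade the sites farther than $|\log h|^c$ from its bounding box before time
$t_-$.
\end{enumerate}
\end{rem}

Theorem \ref{th:main} falls short of the full physical prediction in three
respects, which we leave open.
\begin{enumerate}
\item The logarithms should be absent, and $h^{d-2}\log v(h)$ should converge to a
constant determined by the free energy of steps.
\item Our lower bound on $\tau(z)$ does not grow with $z$. It should grow linearly
until the bulk nucleation time $\exp(\Theta(h^{-(d-1)}))$ is reached.
\item The law should hold whenever the interface is rigid. For $d\ge4$ this means
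at all subcritical temperatures \cite{JL}.
\end{enumerate}

Section \ref{sec:lower} states the equilibrium inequality and deduces part (i).
Part (ii) is proved in Section \ref{sec:upper} from an estimate near a ``$-$''
wall, which is established in Section \ref{sec:wall}. The equilibrium inequality
itself is proved in Section \ref{sec:peel}.

\section{The passage time (lower bound)}\label{sec:lower}

\subsection{A basic tool: peeling a droplet}

\begin{definition}
For $j\in\ZZ$, a \emph{$j$-cluster} of $\sigma$ is a connected component of
$\{x:\ x_d\ge j,\ \sigma_x=+1\}$. For a set $\cA$ of configurations in the support
of $\pi^\eta_\Lambda$, we denote by $\cA_v$ the set of configurations obtained
from an element of $\cA$ by changing exactly $v$ spins of $\Lambda$ from ``$+$''
to ``$-$''.
\end{definition}

\begin{theo}\label{th:peel}
Let $d\ge3$, $\beta\ge\beta_0(d)$ and $h\in\mathbb R$. Let $Q$ be a box and let
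$\ell,V,w$ be positive integers such that
\[
V\le|Q|\qquad\text{and}\qquad\delta:=2|Q|^2e^{-\ell^{1/3}}\le1 .
\]
Let $Q^\downarrow$ be the box $Q$ extended downwards by $\ell$ layers, and let
$\pi=\pi^\eta_\Lambda$ with $\eta\equiv-1$ on $Q^\downarrow\setminus\Lambda$.
Suppose that, for $0\le v<w$, every configuration in $\cA_v$ has for some $j$ a
$j$-cluster $K\subset Q$ with $\ell\le|K|\le V$. Then there is $v\in[w,w+2V]$ such
that
\[
\pi(\cA)\le\delta\,\exp\bigl(2hv-(v/\ell)^\kappa\bigr)\,\pi(\cA_v).
\]
\end{theo}

Up to the factor $\ell$, the exponent is the balance between the field and the rim
for a terrace of volume $v$. We shall verify the hypothesis with the following
observation.

\begin{rem}\label{rem:frag}
Let every component of $U\subset\ZZ^d$ have at least $\ell$ sites, and delete a set
$E$. A component of $U\setminus E$ with fewer than $\ell$ sites must be adjacent to
$E$, so there are at most $2d|E|$ such components. Hence all but at most
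$2d\ell|E|$ sites of $U$ lie in components of $U\setminus E$ that have at least
$\ell$ sites.
\end{rem}

\subsection{Proof of Theorem \ref{th:main}(i)}
Set
\[
\ell=\lceil|\log h|^4\rceil,\qquad V=\lfloor(h\ell^2)^{-(d-1)}\rfloor,\qquad
\Gamma=V^\kappa/\ell^2,\qquad t_0=e^{\Gamma/(2d+2)} .
\]
Then $hV\le\Gamma$, and $t_0\ge t_-$ if $c$ is large enough. Let
$\Lambda=[-n,n]^{d-1}\times[1,n]$ with $n=\lceil Ct_0\rceil$, and let
$\pi=\pi^\xi_\Lambda$. Denote by $K_x$ the $(\ell+1)$-cluster containing $x$, with
$K_x=\emptyset$ if there is none. Consider the decreasing event
\[
S=\{\,|K_x|\le V\text{ for every }x\,\}.
\]

\begin{prop}\label{pr:bottle}
For every $x$,
\[
\pi\bigl(|K_x|\ge V/(2d)\bigm|S\bigr)\le e^{-\Gamma}
\qquad\text{and}\qquad
\pi\bigl(|K_x|\ge\ell\bigm|S\bigr)\le h .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}(i), assuming Proposition
\ref{pr:bottle}]
By monotonicity and translation invariance, $m(t,z)$ is non-increasing in $z$. It
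is therefore enough to consider the site $x=(2\ell+1)e_d$. Freeze the lower
half-space to ``$+$'', which raises the trajectory. By Section \ref{sec:speed}, up
to time $t_0$ and with an error $e^{-t_0}$ in probability, we may then use the
dynamics in $\Lambda$ with boundary condition $\xi$. It starts from the minimal
configuration, so we raise it further by starting from $\pi(\cdot\,|S)$.

Compare this process with the one in which the updates that would leave $S$ are
rejected. The latter is stationary with law $\pi(\cdot\,|S)$. An update merges at
most $2d$ clusters, so a rejection requires a cluster with at least $V/(2d)$ sites.
The expected number of rejections before $t_0$ is thus at most
$t_0|\Lambda|^2e^{-\Gamma}\le C/t_0$. It follows that
\begin{equation}\label{eq:restricted}
m(t,2\ell+1)\le\pi(\sigma_x|S)+C/t_0\qquad\text{for }t\le t_0 .
\end{equation}

Let $D=x+[-\ell,\ell]^d$, and let $P$ be the set of sites of $D$ joined to
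$\ZZ^d\setminus D$ by a path of ``$+$'' spins. If $x\in P$ then $|K_x|\ge\ell$.
Condition on $P$ and on the spins outside $D$. The undetermined spins fill a set
$D'\subset D$ that is surrounded by ``$-$'' spins. The event $S$ puts no
constraint on them, because $|D|\le V$. So their law is $\pi^-_{D'}$, and if
$x\notin P$ the conditional mean of $\sigma_x$ is at most $\pi^-_D(\sigma_x)$. This
quantity is at most $-m^*$ at zero field, and its derivative in $h$ is at most
$|D|$. Therefore
\[
\pi(\sigma_x|S)\le-m^*+h|D|+2h .
\]
Together with \eqref{eq:restricted} this proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:bottle}]
We may assume $x_d\ge\ell+1$. We apply Theorem \ref{th:peel} with
$Q=\{y:\ |y-x|\le V,\ y_d\ge\ell+1\}$. We have $\xi\equiv-1$ on $Q^\downarrow$.
Since $|Q|$ is polynomial in $1/h$ and $\ell^{1/3}\ge|\log h|^{4/3}$, we also have
$\delta\le h$. Note that $\cA\subset S$ implies $\cA_v\subset S$.

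First take $\cA=S\cap\{|K_x|\ge V/(2d)\}$ and $w=\lceil V/(4d^2\ell)\rceil$. For
$v<w$ we have $2d\ell v<V/(2d)$, so the hypothesis follows from Remark
\ref{rem:frag} with $U=K_x$. As $w+2V\le3V$, we get
\[
\pi(\cA|S)\le\exp\bigl(6hV-(w/\ell)^\kappa\bigr)
\le\exp\Bigl(6\Gamma-\frac{\ell^{2-2\kappa}}{4d^2}\,\Gamma\Bigr)\le e^{-\Gamma}.
\]
Next take $\cA=S\cap\{|K_x|\ge\ell\}$ and $w=1$. For $v\le3V$ we have
$2hv\le4v^\kappa/\ell^2\le(v/\ell)^\kappa$. Hence $\pi(\cA|S)\le\delta\le h$.
\end{proof}

\section{The passage time (upper bound)}\label{sec:upper}

For an integer $\ell\ge|\log h|^4$ define
\begin{gather*}
k_\ell=\lceil\ell^3/h\rceil,\qquad \eps_\ell=\exp(-\ell^{1/3}/2),\\
D_\ell=[-\ell,\ell]^d,\qquad
R_\ell=[-k_\ell,k_\ell]^{d-1}\times[-k_\ell,2\ell],\qquad
m_\ell=\pi^+_{D_\ell}(\sigma_0).
\end{gather*}
By monotonicity $m_\ell\ge m^*$, and
\begin{equation}\label{eq:above}
\pi^\eta_\Lambda(\sigma_x)\le m_\ell\qquad\text{whenever }x+D_\ell\subset\Lambda .
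\end{equation}
The next estimate, proved in Section \ref{sec:wall}, is a matching lower bound. The
important point is that the top of $R_\ell$ is only $2\ell$ layers above the
origin.

\begin{prop}\label{pr:wall}
For every integer $\ell\ge|\log h|^4$ we have
$\pi^-_{R_\ell}(\sigma_0)\ge m_\ell-\eps_\ell$. Consequently
$\pi^\eta_\Lambda(\sigma_x)\ge m_\ell-\eps_\ell$ whenever
$x+R_\ell\subset\Lambda$.
\end{prop}

The following property says that a large droplet gains one layer in time $T$.

\begin{definition}
Given an integer $M\ge\ell$, let
\begin{equation}\label{eq:BL}
B=[-M,M]^{d-1}\times[-M,-1],\qquad\Lambda=[-M,M]^d .
\end{equation}
We say that $\mathbf G(\ell,M,T,\alpha)$ holds if the dynamics in $\Lambda$ with
``$-$'' boundary condition and initial law $\pi^-_B$ satisfies
$\EE\,\sigma_0(T)\ge m_\ell-\alpha$.
\end{definition}

\begin{lemma}\label{le:iter}
Assume $\mathbf G(\ell,M,T,\alpha)$. Let $b\ge1$ be an integer and $n=(2b+1)M$.
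Then the dynamics in $[-n,n]^d$ with ``$-$'' boundary condition, started from
$\xi$, satisfies
\[
\EE\,\sigma_y(t)\ge m_\ell-b(2n+1)^d\alpha
\qquad\text{for all }y\in[-b,b]^d\text{ and }t\ge bT .
\]
\end{lemma}

We establish $\mathbf G$ twice. The first version has an error that is only
superpolynomially small in $h$. It is used to obtain the second, whose error is so
small that Lemma \ref{le:iter} applies to exponentially many layers.

\begin{lemma}\label{le:one}
Let $\ell=\lceil|\log h|^4\rceil$ and $k=k_\ell$. Then
$\mathbf G\bigl(\ell,\,2k,\,\exp(C\ell k^{d-2}),\,(3k)^d\eps_\ell\bigr)$ holds.
\end{lemma}

\begin{lemma}\label{le:two}
Let $L=\lceil h^{-4d}\rceil$. If $c$ is large enough, then
$\mathbf G(L,M,T,\sqrt{\eps_L})$ holds for some $M\le h^{-C}$ and $T\le t_+$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}(ii), assuming Lemmas
\ref{le:iter}--\ref{le:two}]
If $z\le\exp(h^{-d})$, use Lemma \ref{le:two}, Lemma \ref{le:iter} with $b=z$, and
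monotonicity. For $t\ge zt_+$ they give
\[
m(t,z)\ge m^*-(7zM)^{d+1}\exp\bigl(-h^{-4d/3}/4\bigr)\ge m^*-\sqrt h .
\]
If $z>\exp(h^{-d})$, let $\ell=\lceil|\log h|^4\rceil$ and compare with the
dynamics in $ze_d+R_\ell$ with ``$-$'' boundary condition. Since
$t\ge z\ge\exp(Ck_\ell^{d-1})$, Section \ref{sec:rough} and Proposition
\ref{pr:wall} give $m(t,z)\ge m^*-3\eps_\ell\ge m^*-\sqrt h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:iter}]
Let $P_t$ and $\pi$ be the semigroup and the equilibrium of the dynamics in
$[-n,n]^d$. For $0\le i\le b$ put $n_i=(2b-i)M$ and
\[
B_i=[-n_i,n_i]^{d-1}\times[-n_i,i],\qquad\mu_i=\pi^-_{B_i}.
\]
By monotonicity $\mu_i\preceq\mu_iP_t\preceq\pi$ for all $t$. If $i<b$ and
$x\in B_{i+1}$, then $x+B\subset B_i$ and $x+\Lambda\subset[-n,n]^d$, with $B$ and
$\Lambda$ as in \eqref{eq:BL}. So property $\mathbf G$ and \eqref{eq:above} yield
\begin{equation}\label{eq:onept}
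\mu_iP_t(\sigma_x)\ge m_\ell-\alpha\ge\pi(\sigma_x)-\alpha
\qquad\text{for }x\in B_{i+1},\ t\ge T .
\end{equation}
Let $f$ be increasing with $|f|\le1$. Let $\tilde f(\sigma)$ be the value of $f$
after the spins outside $B_{i+1}$ have been set to ``$-$''. By \eqref{eq:couple}
and \eqref{eq:onept},
\[
\mu_iP_T(f)\ge\mu_iP_T(\tilde f)\ge\pi(\tilde f)-(2n+1)^d\alpha
\ge\mu_{i+1}(f)-(2n+1)^d\alpha .
\]
The initial configuration dominates $\mu_0$. Apply the last inequality for
$i=0,\dots,b-2$ to functions of the form $P_s\sigma_y$. This gives
\[
\EE\,\sigma_y(t)\ge\mu_{b-1}P_{t-(b-1)T}(\sigma_y)-(b-1)(2n+1)^d\alpha .
\]
Since $[-b,b]^d\subset B_b$, \eqref{eq:onept} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:one}]
Take $M=2k$ in \eqref{eq:BL}. Consider a thin slab and the layer just below it:
\[
\Delta=[-k,k]^{d-1}\times[-2\ell,2\ell],\qquad F=[-k,k]^{d-1}\times\{-2\ell-1\}.
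\]
Let $\phi(\sigma)$ be the equilibrium mean of the spin at the origin in $\Delta$,
when the boundary condition is $\sigma$ on $F$ and ``$-$'' elsewhere. The function
$\phi$ is increasing.

The law $\pi^-_B$ is $\pi^-_\Lambda$ conditioned on a decreasing event. By Section
\ref{sec:cens} we therefore get a lower bound by updating only $\Delta$. The
sections of $\Delta$ orthogonal to $e_1$ have at most $C\ell k^{d-2}$ sites. So by
Section \ref{sec:rough} and monotonicity, for $T=\exp(C\ell k^{d-2})$,
\[
\EE\,\sigma_0(T)\ge\pi^-_B(\phi)-2\eps_\ell .
\]
For $y\in F$ we have $y+R_\ell\subset B$. Proposition \ref{pr:wall} and
\eqref{eq:above} then give $\pi^-_\Lambda(\sigma_y)-\pi^-_B(\sigma_y)\le\eps_\ell$.
By \eqref{eq:couple}, and since $R_\ell\subset\Lambda$,
\[
\pi^-_B(\phi)\ge\pi^-_\Lambda(\phi)-|F|\eps_\ell
\ge\pi^-_{R_\ell}(\phi)-|F|\eps_\ell .
\]
Finally, $\Delta$ is exactly the part of $R_\ell$ above $F$. Hence
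$\pi^-_{R_\ell}(\phi)=\pi^-_{R_\ell}(\sigma_0)\ge m_\ell-\eps_\ell$. The errors add
up to $(|F|+3)\eps_\ell\le(3k)^d\eps_\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:two}]
Keep $\ell$ and $k$ as in Lemma \ref{le:one}, and put
\[
b=3k_L,\qquad n=2k(2b+1),\qquad M=2n,\qquad
T_1=b\exp(C\ell k^{d-2}),\qquad T=LT_1 .
\]
Then $M\le h^{-C}$, and $T\le t_+$ if $c$ is large. Let
$W=[-n,n]^{d-1}\times[-2k_L,n]$. By the \emph{wall dynamics} we mean the dynamics
in $W$ with boundary condition ``$+$'' at heights below $-2k_L$ and ``$-$''
elsewhere.

\smallskip
\emph{Step 1: the wall dynamics started from all ``$+$'' and from all ``$-$''
agree on $R_L$ at time $T_1$ with probability at least $1/2$.}
Let $y\in R_L$. After a vertical translation, the lower process dominates the
process of Lemma \ref{le:iter}. By Lemmas \ref{le:iter} and \ref{le:one}, its mean
at $y$ is at least $m_\ell-h^{-C}\eps_\ell$. The upper process lies below the
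dynamics in $y+D_\ell\subset W$ with ``$+$'' boundary condition. By Section
\ref{sec:rough}, its mean at $y$ is at most $m_\ell+2\eps_\ell$. Since $\eps_\ell$
is smaller than every power of $h$, the claim follows from \eqref{eq:couple} and a
union bound.

\smallskip
\emph{Step 2: repeated trials.}
Let $Y$ be the wall dynamics started from all ``$-$'', and let $Z$ be a stationary
copy. By \eqref{eq:above} and Proposition \ref{pr:wall},
$m_L-\eps_L\le\EE Z_0(T)\le m_L$.

For $1\le i\le L$, let $E_i$ be the event of Step 1 for the two processes restarted
at time $(i-1)T_1$. These events are independent, and on $E_i$ we have $Y=Z$ on
$R_L$ at time $iT_1$. Let $Z^i$ be the dynamics in $R_L$ with ``$-$'' boundary
condition, started at time $iT_1$ from the restriction of $Z(iT_1)$. Then
$Z^i\le Z$ always, and $Z^i\le Y$ on $E_i$. The law of $Z^i$ dominates
$\pi^-_{R_L}$ at all times, so $\PP(Z^i_0(T)\ne Z_0(T))\le\eps_L/2$. Consequently
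$\PP(Y_0(T)\ne Z_0(T))\le2^{-L}+L\eps_L/2$, and
\begin{equation}\label{eq:Y}
\EE\,Y_0(T)\ge m_L-3L\eps_L .
\end{equation}

\smallskip
\emph{Step 3: removal of the wall.}
Let $X$ be the process in the definition of $\mathbf G$. Put
$F=[-n,n]^{d-1}\times\{-2L-1\}$ and $H=F+D_L\subset B$. Let $X^-\le X$ be the
stationary dynamics in $B$ with ``$-$'' boundary condition and $X^-(0)=X(0)$. Let
$X^+\ge X^-$ be a stationary dynamics in $H$ with ``$+$'' boundary condition. As
$H$ lies above the wall, we have $Y\le X^+$.

For $y\in F$ we have $y+R_L\subset B$ and $y+D_L\subset H$. Hence
$\PP(X^-_y(t)\ne X^+_y(t))\le\eps_L/2$ at each time $t$. Once a discrepancy appears
at $y$, it lasts for a unit of time with probability at least $1/e$. Therefore,
outside an event of probability $e(T+1)|F|\eps_L/2$, the processes $X^-$ and $X^+$
agree on $F$ during all of $[0,T]$. In that case $Y\le X$ on $F$ during $[0,T]$. By
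monotonicity the same then holds in the part of $W$ above $F$, which contains the
origin. With \eqref{eq:Y} we obtain
\[
\EE\,X_0(T)\ge m_L-\bigl(3L+e(T+1)|F|\bigr)\eps_L\ge m_L-\sqrt{\eps_L},
\]
because $\log T\le h^{-(d-1)}$ and $\log(1/\eps_L)\ge h^{-4d/3}/2$.
\end{proof}

\section{The equilibrium estimate near a wall}\label{sec:wall}

Here we prove Proposition \ref{pr:wall}. It is classical that a ``$-$'' boundary is
screened at distances of order $1/h$ \cite{Mar,Sc}. We need a much shorter distance
in one direction. Write $k=k_\ell$.

Let $P$ be the set of sites of $D_\ell$ joined to its complement by a path of
``$-$'' spins. Given $P$ and the spins outside $D_\ell$, the undetermined spins have
``$+$'' boundary conditions. Hence
\[
\pi^-_{R_\ell}(\sigma_0)\ge m_\ell-2\pi^-_{R_\ell}(0\in P).
\]
To match the conventions of Theorem \ref{th:peel}, reverse all spins and apply the
reflection $x_d\mapsto\ell-x_d$. The measure becomes the Gibbs measure $\pi$ in
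$[-k,k]^{d-1}\times[-\ell,k+\ell]$ with ``$+$'' boundary condition and field $-h$.
Let $U$ be the union of the $0$-clusters with at least $\ell$ sites, including the
infinite ones. The event $\{0\in P\}$ is mapped into $\{\ell e_d\in U\}$, so it is
enough to prove that
\begin{equation}\label{eq:U}
\pi(\ell e_d\in U)\le\eps_\ell/2 .
\end{equation}

The plan is to cut $U$ off the boundary along a small section and then to peel it.
Put
\[
Q_r=[-r,r]^{d-1}\times[0,r],\qquad u_r=|U\cap Q_r|,\qquad
\theta=\frac h{5d\ell^2}.
\]
Since $\ell\ge|\log h|^4$, we have $\log|Q_k|\le C\ell^{1/4}$. If $\ell e_d\in U$
then $u_\ell\ge1$, and some $r\in(\ell,k]$ satisfies
$u_r-u_{r-1}\le\theta u_{r-1}$. Indeed, otherwise
\[
u_k\ge(1+\theta)^{k/2}\ge e^{\ell/(20d)}>|Q_k| .
\]
Thus the event in \eqref{eq:U} is covered by the events
\[
\mathcal F_{r,a}=\{u_r-u_{r-1}=a,\ u_{r-1}\ge\max(1,a/\theta)\},
\qquad\ell<r\le k,\quad a\ge0 .
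\]

Fix $r$ and $a$. For $\sigma\in\mathcal F_{r,a}$, change the $a$ spins of
$U\cap(Q_r\setminus Q_{r-1})$ to ``$-$'', and let $\cA$ be the set of
configurations so obtained. Each of them has at most $|Q_k|^a$ preimages. The change
costs at most a factor $e^{4d\beta a}$ in weight, because the field favors ``$-$''.
Hence
\[
\pi(\mathcal F_{r,a})\le e^{a\ell}\,\pi(\cA).
\]

Let $w=\max(1,\lceil a\ell/h\rceil)$. For $v<w$ we have $v\le a\ell/h$, and so
$2d\ell(a+v)\le4d\ell^2a/h<u_{r-1}$. By Remark \ref{rem:frag}, every configuration
in $\cA_v$ has a $0$-cluster with at least $\ell$ sites that lies in the original
set $U$ and meets $Q_{r-1}$. Because of the cut, this cluster is contained in
$Q_{r-1}$.

We now apply Theorem \ref{th:peel} with field $-h$, $Q=Q_k$ and $V=|Q_k|$. The box
$Q_k^\downarrow$ contains no frozen site. We get
$\pi(\cA)\le\delta e^{-2hw}\le\delta e^{-2a\ell}$. Summing over $r$ and $a$,
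\[
\pi(\ell e_d\in U)\le2k\delta=4k|Q_k|^2e^{-\ell^{1/3}}\le\eps_\ell/2 .
\]
This proves \eqref{eq:U} and Proposition \ref{pr:wall}.\qed

\section{Proof of Theorem \ref{th:peel}}\label{sec:peel}

The theorem follows by iterating a one-step estimate. We keep its notation and its
assumptions on $Q$, $V$ and $\eta$.

\begin{prop}\label{pr:step}
Suppose that every configuration in $\cB$ has, for some $j$, a $j$-cluster
$K\subset Q$ with $\ell\le|K|\le V$. Then
\[
\pi(\cB)\le|Q|\,e^{-\ell^{1/3}}\sum_{u=1}^{2V}
\exp\bigl(2hu-(u/\ell)^\kappa\bigr)\,\pi(\cB_u).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:peel}, assuming Proposition \ref{pr:step}]
We have $(\cA_v)_u\subset\cA_{v+u}$. So for each $v<w$ there is $u\in[1,2V]$ with
\[
\pi(\cA_v)\le\delta\exp\bigl(2hu-(u/\ell)^\kappa\bigr)\,\pi(\cA_{v+u}).
\]
Start from $v=0$ and iterate until $v\ge w$. The result follows because
$\delta\le1$ and $u\mapsto u^\kappa$ is subadditive.
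\end{proof}

\subsection{Cluster flips and folding}

\begin{lemma}\label{le:fk}
Let $\nu$ be a ferromagnetic Ising measure without field on a finite graph, with
couplings $J_e$ and with some spins frozen. Let $\cE\ne\emptyset$ be a set of
oriented edges and $\cD$ a set of other edges, all with coupling $\beta$. Let $\cB$
be a set of configurations such that, for every $\sigma\in\cB$:
\begin{enumerate}[(a)]
\item the tails of $\cE$ are ``$+$'' and the heads are ``$-$'';
\item the set $A(\sigma)$ of vertices reached from the tails by ``$+$'' paths that
avoid $\cD$ contains no frozen vertex.
\end{enumerate}
Let $\cB'$ be the set of configurations obtained from some $\sigma\in\cB$ by
reversing a non-empty subset of $A(\sigma)$. Then
\[
\nu(\cB)\le e^{-2\beta(|\cE|-|\cD|)}\,\nu(\cB').
\]
\end{lemma}

\begin{proof}
We use the Edwards--Sokal coupling \cite{ES}. Given the spins, an edge with
different spins is closed, and an edge $e$ with equal spins is closed with
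probability $e^{-2J_e}$, independently of the other edges. The event that
$\sigma\in\cB$ and all edges of $\cD$ are closed thus has probability at least
$e^{-2\beta|\cD|}\nu(\cB)$.

On this event, reverse the spins of the open clusters of the tails and keep the edge
variables. These clusters lie in $A(\sigma)$ and contain no frozen vertex, so the
joint weight is unchanged. The map is injective, because the edge variables
determine the reversed set. In the image the spin configuration belongs to $\cB'$,
and every edge of $\cE$ is closed although both of its ends are ``$-$''. So the
image has probability at most $e^{-2\beta|\cE|}\nu(\cB')$.
\end{proof}

We apply Lemma \ref{le:fk} both to the lattice itself and to the following folded
system, which is the one that underlies \cite{vB}. Let $h=0$, fix $j$, and let
$\bar x$ be the mirror image of $x$ in the layer $\Pi=\{x_d=j\}$. Put
\[
\Sigma=\{x:\ x_d\ge j,\ \sigma_x=\sigma_{\bar x}\}\supset\Pi .
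\]

\begin{lemma}\label{le:fold}
Condition $\pi^\eta_\Lambda$ on $\Sigma$ and on the spins outside
$\Sigma\cup\bar\Sigma$. Then $(\sigma_x)_{x\in\Sigma}$ is an Ising model without
field on the graph induced by $\Sigma$. Its couplings are $\beta$ on the edges
inside $\Pi$ and $2\beta$ on the others. A site $x$ is frozen exactly when
$x\notin\Lambda$ or $\bar x\notin\Lambda$.
\end{lemma}

\begin{proof}
An edge inside $\Pi$ contributes $\beta\sigma_x\sigma_y$ to the exponent. The other
edges come in mirror pairs, and a pair contributes
$\beta(\sigma_x\sigma_y+\sigma_{\bar x}\sigma_{\bar y})$. This equals
$2\beta\sigma_x\sigma_y$ if $x,y\in\Sigma$. It vanishes if exactly one of $x,y$ is
in $\Sigma$, and it is fixed by the conditioning if neither is.
\end{proof}

\subsection{Proof of Proposition \ref{pr:step}}
Splitting $\cB$ according to the number of ``$+$'' spins in $\Lambda$ shows that
the field contributes exactly the factor $e^{2hu}$. We may therefore assume $h=0$.

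Call a finite $j$-cluster $K$ a \emph{cap} if $|K|\ge\ell$ and every component of
$K\cap\{x_d>j\}$ has fewer than $\ell$ sites. Every finite cluster with at least
$\ell$ sites contains a cap: raise $j$ for as long as a component with at least
$\ell$ sites remains.

For each $\sigma\in\cB$ choose a cap $K\subset Q$ with $|K|\le V$. Let $j$ be its
level, and let $a$ be the number of sites in its \emph{base} $K\cap\{x_d=j\}$.
Every component above the base sits on a base site, and distinct components sit on
distinct sites. Hence
\begin{equation}\label{eq:cap}
\ell\le|K|\le\ell a,\qquad K\cup\bar K\subset Q^\downarrow .
\end{equation}
In particular, no ``$+$'' spin in $K\cup\bar K$ is frozen. The $a$ edges pointing
down from the base belong to $\partial K$. All other edges of $\partial K$ have a
``$-$'' head.

We shall assign to $\sigma$ a \emph{label} $\lambda$, which has a size
$s(\lambda)$. Writing $\cB^\lambda$ for the set of configurations with label
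$\lambda$, we shall prove that
\begin{equation}\label{eq:gain}
\pi(\cB^\lambda)\le e^{-\beta s(\lambda)}\sum_{u=1}^{2V}
\mathbf 1\bigl\{8s(\lambda)\ge\max(\ell^{1/3},(u/\ell)^\kappa)\bigr\}\,\pi(\cB_u)
\end{equation}
and that, for $\beta\ge\beta_0(d)$,
\begin{equation}\label{eq:entropy}
\sum_\lambda e^{-(\beta-16)s(\lambda)}\le|Q| .
\end{equation}
When the indicator in \eqref{eq:gain} equals one, we have
$e^{-16s(\lambda)}\le\exp(-\ell^{1/3}-(u/\ell)^\kappa)$. So summing
\eqref{eq:gain} over $\lambda$ gives the proposition. There are two kinds of
labels.

\medskip
\noindent{\bf Case A: $|\partial K|\ge4a$.}
The label is $\lambda=\partial K$, with size $s=|\partial K|$. It determines the set
$\cD$ of the $a$ edges pointing down from the base. Apply Lemma \ref{le:fk} to $\pi$
with $\cE=\partial K\setminus\cD$. Here $A(\sigma)=K$ and
$|\cE|-|\cD|=s-2a\ge s/2$. The number $u$ of reversed spins is at most $|K|$, and
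\[
s\ge|K|^{(d-1)/d}\ge\max(\ell^{1/3},u^\kappa).
\]
This proves \eqref{eq:gain}. By Section \ref{sec:outer}, these labels contribute at
most $|Q|\sum_{s\ge1}C_0^se^{-(\beta-16)s}\le|Q|/2$ to the sum in
\eqref{eq:entropy}.

\medskip
\noindent{\bf Case B: $|\partial K|<4a$.}
Now the cap is flat, and we use the rim of its base. The base may have many tiny
components, whose positions would be too costly to record, so we keep only the
larger ones.

Let $a_1\ge a_2\ge\dots$ be the sizes of the components of the base. Let $p$ be the
largest index with $a_p\ge\frac14\sqrt{a/p}$, and $p=0$ if there is none. Then
\[
\sum_{i>p}a_i\le\frac{\sqrt a}4\sum_{i=1}^a\frac1{\sqrt i}\le\frac a2 .
\]
So $p\ge1$, and the first $p$ components contain at least $a/2$ sites. Let
$\gamma_1,\dots,\gamma_p$ be their outer boundaries inside the layer
$\Pi\simeq\ZZ^{d-1}$, and put $s=\sum_i|\gamma_i|$. We have
$|\gamma_i|\ge a_i^\kappa$ and $\kappa\ge1/2$. Therefore
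\begin{equation}\label{eq:s}
s\ge(a/2)^\kappa\qquad\text{and}\qquad s\ge\tfrac14\,p\,(a/p)^{1/4}.
\end{equation}

Choose a tail $x^i$ of each $\gamma_i$. It is a base site, hence also a tail of
$\partial K$. The set $\partial K$ is connected and has fewer than $4a$ edges, and
the tails of adjacent edges are at distance at most one. By walking around a
spanning tree of $\partial K$ we can therefore renumber the components so that
$\sum_{i<p}|x^{i+1}-x^i|\le8a$. Now use the concavity of the logarithm, the
inequality $\log(1+8y)\le4y^{1/4}$ for $y\ge1$, and \eqref{eq:s}. They give
\begin{equation}\label{eq:tour}
\sum_{i<p}\log\bigl(1+|x^{i+1}-x^i|\bigr)\le p\log(1+8a/p)\le16s .
\end{equation}
The label is the sequence $\lambda=(x^i,\gamma_i)_{i\le p}$, with size $s$. It
determines the level $j$.

To prove \eqref{eq:gain}, condition as in Lemma \ref{le:fold} and apply Lemma
\ref{le:fk} to the folded system, with $\cE=\bigcup_i\gamma_i$ and
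$\cD=\emptyset$. The edges of $\cE$ lie in $\Pi$ and go from ``$+$'' to ``$-$''.
Moreover $A(\sigma)\subset K\cap\Sigma$, and by \eqref{eq:cap} this set contains no
frozen site. Reversing $A\subset A(\sigma)$ in the folded system changes the spins
of $A\cup\bar A$ from ``$+$'' to ``$-$''. Their number $u$ satisfies
$1\le u\le2|K|\le2\min(V,\ell a)$. We also have
$4a>|\partial K|\ge\ell^{(d-1)/d}$. So by \eqref{eq:s},
\[
s\ge\Bigl(\frac u{4\ell}\Bigr)^\kappa\ge\frac14\Bigl(\frac u\ell\Bigr)^\kappa
\qquad\text{and}\qquad
s\ge\Bigl(\frac{\ell^{(d-1)/d}}8\Bigr)^\kappa\ge\frac{\ell^{(d-2)/d}}8
\ge\frac{\ell^{1/3}}8 .
\]
Averaging over the conditioning yields \eqref{eq:gain}.

It remains to sum over these labels. By \eqref{eq:tour},
\[
e^{-(\beta-16)s}\le\prod_{i<p}\bigl(1+|x^{i+1}-x^i|\bigr)^{-d}
\prod_{i\le p}e^{-(\beta-16-16d)|\gamma_i|}.
\]
Put $C_1=\sum_{y\in\ZZ^{d-1}}(1+|y|)^{-d}$, which is finite, and
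$q=\sum_{s\ge1}C_0^se^{-(\beta-16-16d)s}$. Since $x^1\in Q$, the labels of Case B
contribute at most $|Q|\sum_{p\ge1}(C_1q)^p$. This is at most $|Q|/2$ if
$\beta_0(d)$ is large enough. We have proved \eqref{eq:entropy}, and with it
Proposition \ref{pr:step}.\qed

\end{document}
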